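\documentclass[11pt,a4paper]{amsart}

\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F_p}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\AG}{\operatorname{AG}}
\newcommand{\PG}{\operatorname{PG}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\eps}{\varepsilon}

\title{Minimal blocking sets of size below $2p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider the minimal blocking sets of $\PG(2,p)$, $p$ prime, with at most
$2p$ points. We show that their sizes, divided by $p$, have only countably
many limit points. In particular, only $o(p)$ sizes occur. We also show that
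at most $p^{C(\eps)}$ minimal blocking sets have size at most $(2-\eps)p$.
The constant $2$ is best possible in both statements. A similar count holds
for sets of at most $p$ points that determine few directions.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{blocking set} of $\PG(2,p)$ is a point set meeting every line. It is
\emph{minimal} if no proper subset has this property. Blokhuis \cite{Blokhuis}
proved that, for odd primes $p$, a minimal blocking set other than a line has
at least $3(p+1)/2$ points. The spectrum problem asks which sizes occur; see
\cite{SGW}. Every size from $2p-1$ to $3p-5$ does \cite{IM,ISW}.

Below $2p$, the restrictions we know of concern sets of R\'edei type. These
have the form $U\cup D(U)$, where $U\subseteq\AG(2,p)$ has $p$ points and
$D(U)$ is its set of directions. Lov\'asz and Schrijver \cite{LS} found the
smallest nontrivial one, and G\'acs \cite{Gacs} showed that the next has at
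least about $5p/3$ points. For noncollinear $U$ with $|U|\le p$, Sz\H{o}nyi
\cite{Szonyi} proved $|D(U)|\ge(|U|+3)/2$, and Sziklai \cite{Sziklai}
recently settled the case of equality. We treat the whole range up to $2p$,
with no assumption on the type.

Let $\Sigma\subseteq[3/2,2]$ be the set of limits in this interval of
sequences $|B|/p$, where $B$ is a minimal blocking set of $\PG(2,p)$ and $p$
runs through a sequence of primes tending to infinity.

\begin{theorem}\label{thm:spectrum}
The closed set $\Sigma$ is countable. Consequently:
\begin{enumerate}
\item only $o(p)$ integers below $2p$ are sizes of minimal blocking sets of
$\PG(2,p)$;
\item every open interval in $[3/2,2]$ has an open subinterval which, for all
large $p$, contains none of the ratios $|B|/p$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:count}
For every $\eps>0$ there is a $C$ such that, for every prime $p$, the plane
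$\PG(2,p)$ has at most $p^C$ minimal blocking sets of size at most $(2-\eps)p$.
\end{theorem}

\begin{theorem}\label{thm:directions}
For every $\eps>0$ there is a $C$ such that, for every prime $p$, some family
of at most $p^C$ subsets of $\AG(2,p)$ has the following property. Every
noncollinear $U$ with $|U|\le p$ and $|D(U)|\le|U|-\eps p$ is contained in a
member $U^*$ of the family with $D(U^*)=D(U)$.
\end{theorem}

The graphs of the permutations of $\F$ give $p!$ minimal blocking sets of size
at most $2p-1$, so Theorem~\ref{thm:count} fails for $\eps=0$. Megyesi's
examples have $2p+1-|H|$ points, where $H$ is a proper subgroup of
$\F^\times$. Thus $\Sigma$ contains $2-1/r$ for every $r\ge2$; see \cite{HM}
for further examples. We do not determine $\Sigma$ or classify the sets, and we
obtain no explicit value of $C$.

The R\'edei polynomial gives a rational function that is constant along many
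lines of the dual plane, as in \cite{Blokhuis,Sziklai}. Our main step shows
that this function solves a complete system of differential equations of
bounded order and degree. The count follows from this. For the spectrum, we use
Stepanov's method \cite{Stepanov} to show that the equations determine the
densities of the line intersection numbers.

The auxiliary polynomials of Section~3 adapt two earlier ideas. One is
Demailly's averaging over jets of high order \cite{Demailly}. The other is the
hidden-derivative interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng
for Reed--Solomon codes; see \cite{HKS,Jeronimo}. No theorem from these works
is assumed.

We mostly work with a sequence of primes $p\to\infty$, and omit the index. Fix
a nonprincipal ultrafilter on the indices. Equalities, limits and the symbols
$O,o$ are understood along it. Sequences of elements of $\overline{\F}$ then
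form a field $\K$ of characteristic zero, and so do sequences of rational
functions. A polynomial over $\K$ is the same thing as a sequence of
polynomials of bounded degree. The elements $X,Y,X^p,Y^p$ are algebraically
independent over $\K$, and the last two have derivative zero. The degree of a
rational function is the larger of the degrees of its coprime numerator and
denominator.

\section{The R\'edei argument}

For $P=(a,b)\in\AG(2,p)$, put $L_P=X+aY-b$. Say that $v\in\F(X,Y)$
\emph{fits} $P$ if $v$ is regular along the line $L_P=0$ and restricts to the
constant $a$ there. The function
\[
 v_0=-\frac{X^p-X}{Y^p-Y}
\]
fits every point. Call $v$ \emph{$\eps$-rich} if its degree $d$ is at most $p$
and it fits at least $2d+\eps p$ points.

Let $B$ be a minimal blocking set of size $p+1+d\le(2-\eps)p$. Take a tangent
of $B$ as the line at infinity, with the vertical direction as its point in
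$B$. Let $U$ be the affine part of $B$. Every nonvertical line meets $U$, so
$R=\prod_{P\in U}L_P$ vanishes on $\F^2$. Division gives Blokhuis'
decomposition
\begin{equation}\label{eq:redei}
 R=(X^p-X)A+(Y^p-Y)S,\qquad \deg A,\deg S\le d.
\end{equation}
The polynomials $A,S$ are coprime. Otherwise both would be divisible by some
$L_P$, so $R/L_P$ would vanish on $\F^2$ and $P$ would be redundant.

On $L_P=0$ we have $X^p-X=-a(Y^p-Y)$, and hence $S=aA$. Thus $L_P\nmid A$, and
$v=S/A$ fits all $p+d$ points of $U$. It is $\eps$-rich, it determines $R$, and
\begin{equation}\label{eq:rho}
 v-v_0=\frac{R}{(Y^p-Y)A}.
\end{equation}

For any sequence of functions $v$, define
\[
 E_n=\K\bigl(X,Y,X^p,Y^p,\ \partial_X^i\partial_Y^jv\ (i+j\le n)\bigr),
 \qquad E=\bigcup_nE_n.
\]
All three theorems rest on the following result, proved in Section~4.

\begin{proposition}\label{prop:finite}
For a sequence of $\eps$-rich functions with $\eps>0$ fixed, we have $E=E_n$
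for some $n$.
\end{proposition}

\section{An inequality for independent derivatives}

In this section the functions are sequences of rational functions of one
variable, of degree $O(p)$, over algebraically closed fields containing
$\overline{\F}$. The letter $x$ runs over the points of the projective line.
The derivative of a function regular at $x$ is again regular at $x$, also when
$x=\infty$.

Let $F$ be a field of such functions, finitely generated over $\K$. Let
$w=(w_1,\ldots,w_q)^t$ be a vector of such functions. Assume that
\begin{equation}\label{eq:free}
 \begin{gathered}
 \text{the derivative of every element of $F$ lies in }F+Fw_1+\cdots+Fw_q,\\
 \text{the $w_j^{(n)}$ $(n\ge0)$ are algebraically independent over $F$.}
 \end{gathered}
\end{equation}
A \emph{chart} is a vector $z$ such that $w=Mz+b$ with
$M\in\operatorname{GL}_q(F)$ and $b\in F^q$. We call $\det M$ its
\emph{determinant}.

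\begin{lemma}\label{lem:main}
Fix finitely many charts. Suppose that each point $x$ is assigned one of them,
with matrix $M_x$, whose entries $z_j$ are regular at $x$. Then
\[
 \sum_x\ord_x\det M_x\le o(p).
\]
\end{lemma}

\begin{proof}
Apply Gaussian elimination to $M_x$, always pivoting on an entry of least order
at $x$. This gives $M_x=L\Delta L_1$ with
$\Delta=\operatorname{diag}(\delta_1,\ldots,\delta_q)$, where $L,L_1$ are
regular at $x$ and have determinant $\pm1$. The factors are matrices over $F$
and depend only on the chart and the pivot positions. Replace $z$ by $L_1z$. We
then have a finite list of charts with $M=L\Delta$, and $L$ is regular at every
point assigned to the chart.

Take generators of $F$ and invert one common denominator. This yields a
finitely generated $\K$-algebra $\mathcal A\subseteq F$ that contains the
entries of all $L^{\pm1},\Delta^{\pm1},b$, and whose derivatives lie in
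$\mathcal A+\sum_j\mathcal Aw_j$. Fix finitely many generators of $\mathcal A$
including these entries, and add the entries of all the vectors $z$ to the list
of \emph{generators}. Let $\mathcal B_D$ be the $\K$-span of the products of at
most $D$ generators. By Hilbert's theorem, $\dim\mathcal B_D$ has order of
magnitude $D^\nu$ for some $\nu$. The constants $C_i$ below depend only on
these data.

Regard the $w_j^{(n)}$ and $z_j^{(n)}$ with $n\ge1$ as \emph{variables} of
weight $n$, and give the generators weight zero. In each chart,
\begin{equation}\label{eq:expand}
 w^{(n)}=L\Delta z^{(n)}+\sum_{i=1}^n\Gamma_{n,i}.
\end{equation}
Here each entry of the \emph{correction} $\Gamma_{n,i}$ is a linear combination
of products of weight $n-i$, with at most $C_1i$ generators and $z$-variables
in each product. This follows by induction on $n$. Differentiating $z_j$ or a
variable raises the weight by one and preserves the number of factors.
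Differentiating a generator of $\mathcal A$ preserves the weight and adds
boundedly many factors.

Fix $0<\eta<1$. We choose $r$ large and then $W$ large. Put
\[
 H=\sum_{n=1}^r\frac1n,\qquad m=\Bigl\lfloor\frac{WH}{qr+1}\Bigr\rfloor,
 \qquad s=\lfloor\eta m\rfloor.
\]
Consider the $\mathcal N$ monomials of weight at most $W$ in the variables with
$n\le r$. Call a monomial \emph{typical} if its weight exceeds $W-s$ and, for
each $j$, its degree in the variables with lower index $j$ differs from $m$ by
at most $s$.

Let $\kappa_{jn}$ be the exponents of a random monomial. As $W\to\infty$, the
vector $(n\kappa_{jn}/W)$ becomes uniform on the standard simplex of dimension
$qr$. Its coordinates then have mean $1/(qr+1)$, variance at most $1/(qr+1)^2$
and negative covariances. By Chebyshev's inequality, the limiting proportion of
monomials violating a degree condition is at most $2q/(\eta H)^2$. The limiting
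proportion with weight at most $W-ls$ is
\[
 \Bigl(1-\frac{l\eta H}{qr+1}\Bigr)_+^{qr}\le e^{-l\eta H/2}.
\]

We seek a nonzero linear combination $\Phi$ of typical $w$-monomials, with
coefficients in $\mathcal B_s$, whose expansion by \eqref{eq:expand} in every
chart involves only typical $z$-monomials. For large $r$ and $W$ there are at
least $C_2^{-1}(\eta m)^\nu\mathcal N$ unknowns over $\K$. The coefficient of a
$z$-monomial of weight greater than $W-(l+1)s$ lies in
$\mathcal B_{C_3(l+1)m}$. So the number of linear conditions is at most
\[
 C_4m^\nu\mathcal N\Bigl(\frac{2q}{(\eta H)^2}
 +\sum_{l\ge1}(l+1)^\nu e^{-l\eta H/2}+o_{W\to\infty}(1)\Bigr).
\]
Since $H\to\infty$ with $r$, there is a nonzero solution. By \eqref{eq:free},
it is a nonzero function $\Phi$.

Consider a term in the expansion that contributes to a typical $z$-monomial. It
has lost less than $s$ in weight, so its corrections contain at most $C_1s$
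factors altogether. Each remaining factor is an entry of $L$ times some
$\delta_jz_j^{(n)}$, and each index $j$ occurs $m+O(s)$ times among them. Hence
the term is a product of $(\det\Delta)^m$, entries of $L$, variables, and an
element of $\mathcal B_{C_5s}$.

Let $\lambda_x\ge0$ be the largest pole order of a generator at $x$. In the
chart assigned to $x$, the variables and the entries of $L$ are regular.
Therefore
\[
 \ord_x\Phi\ge m\ord_x\det M_x-C_5s\lambda_x.
\]
Now $\sum_x\ord_x\Phi=0$ and $\sum_x\lambda_x\le C_6p$. This gives
$\sum_x\ord_x\det M_x\le C_5C_6\eta p$, and $\eta$ was arbitrary.
\end{proof}

\section{Differential equations and the count}

We need two algebraic lemmas. The first concerns polynomials with an extra
slope variable, which also appear in Lewko's incidence bound \cite{Lewko}.

\begin{lemma}\label{lem:web}
Let $0\ne H\in\overline{\F}[X,Y,Z]$ have degree $h<p$ in $X,Y$ and degree $q$
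in $Z$. With at most $(2q+1)h$ exceptions, the points $(a,b)$ for which
$H(b-aY,Y,a)=0$ identically lie on a curve of degree at most $q$.
\end{lemma}

\begin{proof}
Both degrees are additive, so we may assume that $H$ is irreducible. If $q=0$,
each such point $P$ gives a factor $L_P$ of $H$. Suppose that $q\ge1$.
Differentiating the identity shows that $H^*=H_Y-ZH_X$ satisfies it too.

If $H^*\ne0$, then it is coprime to $H$, since its degree in $X,Y$ is smaller.
Their resultant in $Z$ is nonzero, has degree at most $(2q+1)h$, and is
divisible by every such $L_P$.

If $H^*=0$, then $H=\Psi(Z,X+YZ)$ for a polynomial $\Psi$, because $h<p$. The
degree of $H$ in $Z$ equals the total degree of $\Psi$, and $\Psi(a,b)=0$.
\end{proof}

For a binary form $\omega=\sum\omega_{ij}\xi^i\zeta^j$, write
$\omega[v]=\sum\omega_{ij}\partial_X^i\partial_Y^jv$.

\begin{lemma}\label{lem:symbol}
Either the partial derivatives of $v$ of positive order are algebraically
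independent over $E_0$, or there is a nonzero form $\sigma\in E[\xi,\zeta]$, of
some degree $q\ge0$, with the following properties. For all large $n$, and for
forms of degree $n$ over $E_{n-1}$:
\begin{enumerate}
\item[(a)] if $\sigma\mid\omega$, then $\omega[v]\in E_{n-1}$;
\item[(b)] if $\omega_1,\ldots,\omega_q$ are linearly independent modulo
$\sigma$, then the $\omega_i[v]$ are algebraically independent over $E_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n\ge1$, and let $\Psi=0$ be a polynomial relation over $E_{n-1}$ among the
derivatives $v_{ij}=\partial_X^i\partial_Y^jv$ with $i+j=n$. Its \emph{symbol}
is $\sum(\partial\Psi/\partial v_{ij})\xi^i\zeta^j$. Let $J_n$ be the $E$-span
of all these symbols. In characteristic zero, the Jacobian criterion shows that
the $\omega_i[v]$ are algebraically independent over $E_{n-1}$ exactly when the
$\omega_i$ are linearly independent modulo $J_n$.

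Differentiating $\Psi=0$ with respect to $X$ or $Y$ gives a relation over $E_n$
that is linear in the derivatives of order $n+1$. Its symbol is $\xi$ or
$\zeta$ times the old one. Hence $J=\bigoplus J_n$ is a homogeneous ideal. If
$J=0$, the first alternative holds.

Otherwise let $\sigma$ be the greatest common divisor of $J$. For large $n$,
the space $J_n$ consists of all multiples of $\sigma$ of degree $n$, which
gives (b). It also equals $\xi J_{n-1}+\zeta J_{n-1}$. So it is spanned by
symbols of linear relations over $E_{n-1}$, which gives (a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Let $v$ have degree $d\le p$ and fit $N\ge2d+\eps p$ points. We may assume that
$\rho=v-v_0\ne0$. If $v$ fits $P$, then $\rho$ vanishes along $L_P=0$, and the
derivation $\partial_Y-v_0\partial_X$ is tangent to this line. Therefore
\[
 \psi=\frac{\rho_Y-v_0\rho_X}{\rho}
\]
is regular along the line. Its part of first order in $v$ is
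$(\zeta-v_0\xi)[v]/\rho$.

We apply Lemma~\ref{lem:main} on the generic line $Y=s+tX$, where $s,t$ are
indeterminates. Differentiation along it is
$\partial=\partial_X+t\partial_Y$; put $\theta=\xi+t\zeta$. The generic line
meets every irreducible curve over $\overline{\F}$ transversally, and it meets
different curves at different points. Regularity along a curve, including the
line at infinity, is preserved by $\partial_X$ and $\partial_Y$. Write $x_P$
for the intersection with $L_P=0$.

For suitable $q$ and large $n$, we shall use
\[
 w=\bigl(\partial^{\,n-j}\partial_Y^jv\bigr)_{0\le j<q}.
\]
There are two \emph{standard charts}. One is $w$ itself, with determinant $1$.
The other is obtained by replacing $v$ with $1/v$, and has determinant
$\pm v^{2q}$. Use the second at the poles of $v$ and the first elsewhere. They
then contribute at least $-2qd$ to the sum in Lemma~\ref{lem:main}.

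Suppose first that the derivatives of $v$ are independent. Fix $q>1+2/\eps$ and
$n>q$. Let $F$ be generated over $E_0(t)$ by the $\partial^i\partial_Y^jv$ with
$j<q$ and $i+j<n$. Then \eqref{eq:free} holds. At the $N$ points $x_P$, use the
chart
\[
 \partial^nv,\qquad \partial^{\,n-1-j}\partial_Y^j\psi\quad(0\le j<q-1).
\]
Since $\zeta-v_0\xi=(1+tv_0)\zeta-v_0\theta$, its matrix is triangular, with
determinant $\bigl(\rho/(1+tv_0)\bigr)^{q-1}$. This has order at least $q-1$ at
$x_P$. With the standard charts elsewhere, we get $(q-1)N\le2qd+o(p)$. This
contradicts the choice of $q$.

Thus the second alternative of Lemma~\ref{lem:symbol} holds. If $q=\deg\sigma$
is zero, then (a) proves the proposition. Assume that $q\ge1$. Since
$\sigma(-t,1)\ne0$, the forms $\theta^{n-j}\zeta^j$ with $j<q$ are a basis of
the forms of degree $n$ modulo $\sigma$. Hence \eqref{eq:free} holds with
$F=E_{n-1}(t)$ for large $n$. For each $p$, scale $\sigma$ so that its
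coefficients are coprime polynomials in $X,Y$, and let $h$ be their largest
degree.

We claim that $h=o(p)$. For a set $I$ of $q$ monomials of degree $n$ in
$\xi,\zeta$, let $\pi_I$ be their determinant modulo $\sigma$ in the above
basis. If $\pi_I\ne0$, then $(\omega[v])_{\omega\in I}$ is a chart with
determinant $1/\pi_I$. Likewise $(\omega[1/v])_{\omega\in I}$ is a chart with
determinant $\pm v^{2q}/\pi_I$. At each point $x$, choose $I$ minimizing
$\ord_x\pi_I$, and use the second chart if $x$ is a pole of $v$.

Up to signs, the vector $(\pi_I)$ is proportional to the vector of maximal
minors of the matrix of multiplication by $\sigma$, from degree $n-q$ to degree
$n$. These minors are forms of degree $n-q+1$ in the coefficients of $\sigma$,
and they vanish simultaneously only for the zero form. Hence
$-\sum_x\min_I\ord_x\pi_I=(n-q+1)h$. Lemma~\ref{lem:main} gives
\[
 (n-q+1)h\le2qd+o(p).
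\]
Since $n$ can be arbitrarily large, the claim follows.

Now fix a large $n$. For all but $o(p)$ of the $N$ points $P=(a,b)$, we exhibit
a chart regular at $x_P$ whose determinant has order at least $q$ there.

Suppose that $\sigma(1,a)$ does not vanish identically on $L_P=0$. Take the
chart $(\partial^{\,n-1-j}\partial_Y^j\psi)_{j<q}$. The inverse of its matrix
represents multiplication by $(\zeta-v_0\xi)/(\rho\theta)$ modulo $\sigma$.
Evaluating this multiplier at the roots of $\sigma$ shows that the determinant
of the chart is
\[
 \pm\rho^q\,\frac{\sigma(-t,1)}{\sigma(1,v_0)}.
\]
The denominator is a unit at $x_P$, so the order is at least $q$.

Apply Lemma~\ref{lem:web} to $\sigma(1,Z)$. All but $o(p)$ of the remaining
points are nonsingular points of a reduced curve $\Psi=0$ of degree at most
$q$. The function $\Theta=\Psi(v_0,X+Yv_0)$ lies in $\K(X,Y,X^p,Y^p)$. We have
\[
 v_0=a+\frac{L_P-L_P^p}{Y^p-Y},\qquad
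 X+Yv_0=b+\frac{Y^pL_P-YL_P^p}{Y^p-Y}.
\]
So at such a point $P$,
\[
 \Theta\equiv\frac{\Psi_1(P)+Y^p\Psi_2(P)}{Y^p-Y}\,L_P\pmod{L_P^2},
\]
where $\Psi_1,\Psi_2$ are the partial derivatives. Thus $\Theta$ has a simple
zero along $L_P=0$, and $\rho/\Theta$ is regular there. The chart
$(\partial^{\,n-j}\partial_Y^j(\rho/\Theta))_{j<q}$ has determinant $\Theta^q$,
as required.

Using the standard charts at all other points, Lemma~\ref{lem:main} gives
$qN\le2qd+o(p)$. This contradicts $N\ge2d+\eps p$.
\end{proof}

We count solutions by their Taylor coefficients, as Kopparty \cite{Kopparty}
does in one variable.

\begin{proposition}\label{prop:count}
For every $\eps>0$ there is a $C$ such that $\F(X,Y)$ contains at most $p^C$
functions that are $\eps$-rich.
\end{proposition}

\begin{proof}
There is a constant $C_0$ such that, for $p>C_0$, every $\eps$-rich $v$
satisfies a system
\begin{equation}\label{eq:system}
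 \mathcal G\cdot\partial_X^i\partial_Y^jv=\mathcal F_{ij}\qquad(i+j=n)
\end{equation}
with $1\le n\le C_0$. Here $\mathcal G$ and the $\mathcal F_{ij}$ are
polynomials over $\overline{\F}$, of degree at most $C_0$, in $X,Y,X^p,Y^p$ and
the derivatives of order less than $n$, and $\mathcal G$ does not vanish at
$v$. Indeed, counterexamples with $C_0\to\infty$ would form a sequence
contradicting Proposition~\ref{prop:finite}. Expanding the coefficients in a
basis over $\F$, we may take them in $\F$. There are thus $p^{O(1)}$ systems.

For large $p$, choose a point of $\mathbb F_{p^2}^2$ at which $v$ is regular
and $\mathcal G$ is nonzero. This is possible because the polynomials to be
avoided have degree $O(p)$. Let $c_{kl}$ be the Taylor coefficients of $v$
there.

If the least nonnegative residues of $k,l$ modulo $p$ have sum at least $n$,
then some derivative of order $n$ multiplies $c_{kl}$ by a nonzero scalar. In
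that case \eqref{eq:system} determines $c_{kl}$ from the coefficients of
smaller total degree. Only $O(n^2)$ pairs with $k+l\le2p$ are not of this kind.
The coefficients with $k+l\le2p$ determine $v$, since its degree is at most
$p$. This proves the bound for large $p$. The remaining primes are covered by
increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Section~2, the blocking set is determined by a choice of coordinates and an
$\eps$-rich function. Apply Proposition~\ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directions}]
We may assume that $p$ is large. Choose affine coordinates with
$\infty\in D=D(U)$. Let $\Delta$ be the product of the $Y-y$ over the finite
$y\in D$. We follow \cite[Section~2]{Sziklai}. The remainder of $X-X^p$ on
division by $\prod_{P\in U}L_P$, as a polynomial in $X$, has total degree at
most $p$ and vanishes for $Y\in\F\setminus D$. It therefore equals
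$S\cdot(Y^p-Y)/\Delta$ with $\deg S\le|D|-1$. Moreover, $S=a\Delta$ on $L_P=0$
for every $P=(a,b)\in U$.

Homogenize $S,\Delta$ to degree $|D|-1$, and put
\[
 G=(Z\Delta,\ ZS,\ X\Delta+YS).
\]
This vector assigns to the line $X+\alpha Y-\beta Z=0$ a point $(1:\alpha:\beta)$
of its projective closure. On the pencil through any $P\in U\cup D$, it is a
multiple of $P$.

The entries of $G$ are coprime. Indeed, after removal of a common factor, $G$
would still vanish at every line joining two points of $U$. So every linear
factor of $Z\Delta$ would remain in its first entry.

Let $U^*$ be the set of all affine points $P$ such that $G$ is a multiple of
$P$ on the pencil through $P$. Then $U\subseteq U^*$. A line joining two points
of $U^*$ is a zero of $Z\Delta$, so $D(U^*)=D$.

It remains to count the possible $G$ up to scalars. By averaging, some line
contains at most one point of $U\cup D$. Move this line to infinity by a
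projectivity. The ratio $v$ of the second entry of the transformed $G$ to the
first has degree at most $|D|$. It fits at least $|U|+|D|-1$ points, so it is
$(\eps/2)$-rich. It determines the transformed $G$, which is proportional to
$(1,v,X+Yv)$. Proposition~\ref{prop:count} completes the proof.
\end{proof}

\section{Densities and the spectrum}

Put $T=X-X^p$, so that $T'=1$. For a sequence $\phi\in\F(X)$, let $z(\phi)$ be
the limiting proportion of the $c\in\F$ with $\phi(c)=0$. The next lemma
compares two sequences, possibly over different sequences of primes.

\begin{lemma}\label{lem:density}
Let $0<\eta<1/2$. Let $\phi,\tilde\phi$ have degree $O(p)$ and at most
$\eta^2p$ distinct poles each. Suppose that $X,T,\phi,\phi',\ldots$ satisfy the
same polynomial relations over $\Q$ as $X,T,\tilde\phi,\tilde\phi',\ldots$, and
that they generate a field of transcendence degree at most $\delta$. Then
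$|z(\phi)-z(\tilde\phi)|=O_\delta(\eta)$.
\end{lemma}

\begin{proof}
Give $\phi^{(i)}$ weight $i$. Let $V(m,W)$ be the $\Q(X)[T]$-module generated
by the monomials in $\phi,\phi',\ldots$ of degree at most $m$ and weight at
most $W$. It is free, of some rank $h(m,W)$.

Since $\phi$ satisfies an algebraic differential equation, it lies in a
finitely generated $\Q(X,T)$-algebra, inside the field above, that is closed
under differentiation. Differentiation raises the degree in its generators by a
bounded amount. Hence $h(m,W)=O((m+W)^\delta)$. With
$W_m=\lfloor(1+\eta)^m\rfloor$, there are therefore arbitrarily large $m$ for
which
\begin{equation}\label{eq:slow}
 h(m+1,W_{m+1})\le(1+\eta)^{\delta+1}h(m,W_m).
\end{equation}
For such an $m$, put
\[
 h=h(m,W_m),\quad \mu=W_{m+1}-W_m,\quad
 V_1=V(m,W_{m+1}),\quad V_2=V(m+1,W_{m+1}).
\]

Consider a $\Q(X)$-linear map $\lambda$ on $V_1$ of finite rank $r$. Let
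$\mathcal S\subseteq\F$ contain no pole of $\phi$. Suppose that every element
of $\ker\lambda$ vanishes at all but $O(1)$ points of $\mathcal S$. We claim
that, for large $m$,
\begin{equation}\label{eq:stepanov}
 \lim|\mathcal S|/p\le r/h+2\eta.
\end{equation}
Choose monomials $\beta_1,\ldots,\beta_h\in V(m,W_m)$ that are independent over
$\Q(X,T)$. Put $\mu_0=\lfloor\mu r/h\rfloor+1$, and consider
\[
 \Phi=\sum_{i<\mu_0}\sum_{j=1}^ha_{ij}(X)T^i\beta_j,\qquad
 a_{ij}\in\Q[X],\quad\deg a_{ij}<D.
\]
Its derivatives of order less than $\mu$ lie in $V_1$. Requiring them to lie in
$\ker\lambda$ imposes at most $\mu r(D+O(1))$ linear conditions on $\mu_0hD$
unknowns. For a large fixed $D$, there is a solution $\Phi\ne0$.

This function has a zero of multiplicity at least $\mu$ at all but $O(1)$
points of $\mathcal S$. Counting its poles, we find
\[
 \mu(|\mathcal S|-O(1))\le\mu_0p+m\deg\phi+W_m\eta^2p+O(1).
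\]
As $m\to\infty$, we have $m/\mu\to0$ and $W_m/\mu\to1/\eta$. This proves
\eqref{eq:stepanov}.

Let $r$ be the rank of the map $V_1\to V_2/TV_2$ given by multiplication by
$\phi$. Since $T$ vanishes on $\F$, we can apply \eqref{eq:stepanov} to this
map and the points where $\phi$ is regular and nonzero. We obtain
$1-\eta^2-z(\phi)\le r/h+2\eta$.

Next apply \eqref{eq:stepanov} to the natural map $V_1\to V_2/(\phi V_1+TV_2)$
and the zeros of $\phi$. The target has dimension $h(m+1,W_{m+1})-r$, so
\eqref{eq:slow} gives $z(\phi)\le1-r/h+O_\delta(\eta)$.

Thus $z(\phi)=1-r/h+O_\delta(\eta)$. The integers $r,h$ and the admissible
values of $m$ depend only on the polynomial relations. So the same estimate
holds for $\tilde\phi$.
\end{proof}

Now take a sequence of minimal blocking sets with $|B|/p\to\beta<2$, and use
the notation of \eqref{eq:redei}. For $c\in\F$, let $U_c$ be the set of points
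$(a,c)\in U$, and put
\[
 k_c=|U_c|,\qquad o_c=\sum_{(a,c)\in U_c}\ord_{Y=0}A(c-aY,Y).
\]
A shear of $\AG(2,p)$ translates $Y$ by an element of $\F$. Summed over all $p$
shears, $\sum_ck_c(k_c-1)$ totals at most $|U|^2$, and $\sum_co_c$ totals at
most $d|U|$. We may therefore choose coordinates in which
\begin{equation}\label{eq:tail}
 \sum_ck_c=|U|,\qquad \sum_c(k_c^2+o_c)\le8p.
\end{equation}

By \eqref{eq:rho}, the function $f=A/R$ belongs to $E$. Expand it as
\[
 f=\sum_{n\ge0}f_n(X)Y^n.
\]
Each $f_n$ has degree $O(p)$. Its finite poles lie in $\F$, and its pole at $c$
has order at most $(n+1)k_c$. Define the \emph{type} of the sequence to be the
set of all polynomial relations over $\Q$ among $X$, $T$ and the $f_n^{(i)}$,
$n,i\ge0$.

\begin{lemma}\label{lem:types}
Only countably many types occur. For each of them, $X$, $T$ and the $f_n^{(i)}$
generate a field of finite transcendence degree.
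\end{lemma}

\begin{proof}
By Proposition~\ref{prop:finite}, every element of $E$ satisfies an algebraic
differential equation with respect to $X$, and another with respect to $Y$,
with coefficients in $\K[X,T,Y,Y^p]$. Expansion in powers of $Y$ sends $Y^p$ to
zero. Before expanding an equation, we divide it by the largest possible power
of $Y^p$, so that it stays nontrivial.

Do this for the $X$-equation of $\partial_Y^nf$. Then divide by the largest
possible power of $Y$ and set $Y=0$. The result is a nontrivial differential
equation for $f_n$ over $\K[X,T]$.

The $Y$-equation of $f$ similarly gives a nontrivial equation $\mathcal F=0$
for the series $\sum f_nY^n$, with coefficients in $\K[X,T,Y]$. We now use an
argument of Hurwitz \cite{Hurwitz}. Replacing $\mathcal F$ by a suitable
partial derivative, we may assume that its linearization at the series is a
nonzero operator. This operator sends $Y^n$ to $\chi(n)Y^{n+s}$ plus higher
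terms, for a fixed integer $s$ and a nonzero polynomial $\chi$. For large $n$,
we have $\chi(n)\ne0$ and
\[
 \mathcal F\Bigl(\sum_{i<n}f_iY^i\Bigr)\equiv-\chi(n)f_nY^{n+s}
 \pmod{Y^{n+s+1}},
\]
since the nonlinear terms have order $2n-O(1)$. The coefficients of $\chi$ are
polynomials in those of $\mathcal F$ and finitely many $f_i$. So there is an
$n_0$ such that $\mathcal F$ and $f_0,\ldots,f_{n_0}$ determine all later $f_n$
by a rational recursion.

Let $F$ be the differential field generated over $\Q$ by $X,T,f_0,\ldots,f_{n_0}$,
the constants in the equations of these $f_n$, and the constants in
$\mathcal F$. It contains every $f_n$. Its generators are differentially
algebraic, so it is finitely generated as a field.

The type is determined by $F$, its derivation, and the finite data
$X,T,f_0,\ldots,f_{n_0},\mathcal F$. Up to isomorphism, there are only
countably many finitely generated fields with a derivation and finitely many
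marked elements.
\end{proof}

\begin{lemma}\label{lem:size}
Two sequences of the same type have the same limit $\beta$.
\end{lemma}

\begin{proof}
Let $\gamma_j$ be the limiting proportion of the $c\in\F$ with $k_c\ge j$. By
\eqref{eq:tail}, $\beta=\sum_{j\ge1}\gamma_j$. It therefore suffices to show
that the type determines each $\gamma_j$.

We first recover $k_c$ from the $f_n$. The partial fraction decomposition in
$X$ is $f=\sum_Pr_P(Y)/L_P$, where $r_P$ is the restriction of $A/R_X$ to
$L_P=0$. Expanding in $Y$ gives
\[
 M_i(Y):=\sum_nY^n\Res_{X=c}\bigl((X-c)^if_n\bigr)
 =\sum_{P=(a,c)\in U_c}r_P(Y)(-aY)^i.
\]
Put $H_l=\det(M_{i+i'})_{0\le i,i'<l}$. Then $H_l=0$ for $l>k_c$. For
$l=k_c\ge1$, the Vandermonde formula makes $H_l$ a nonzero constant times
$Y^{l(l-1)}\prod_{P\in U_c}r_P$. The restriction of $R_X$ to each of these $l$
lines has order $l-1$ at $Y=0$. Hence $H_{k_c}$ has order exactly $o_c$.

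Fix $j$ and $0<\eta<1/2$, and take an integer $J\ge\max(j,16/\eta^2)$. Call $c$
\emph{good} if $k_c\le J$ and $o_c\le J$. By \eqref{eq:tail}, at most
$\eta^2p/2$ points are not good. For good $c$, we have $k_c<j$ if and only if
\begin{equation}\label{eq:hankel}
 H_l\equiv0\pmod{Y^{J+1}}\qquad(j\le l\le J).
\end{equation}

Put $e=J(J+1)$. The functions $T^ef_n$ with $n\le J$ are regular at the good
points and at the finite points outside $\F$. Since $T=(X-c)-(X-c)^p$, the
residue of $(X-c)^if_n$ at a good point $c$ is the Taylor coefficient of
$T^ef_n$ of order $e-1-i$, or zero if $i\ge e$. Thus \eqref{eq:hankel} says
that $\phi_1(c)=\cdots=\phi_u(c)=0$. Here the $\phi_i$ are fixed polynomials
over $\Q$ in the $T^ef_n$ and their derivatives.

Choose integers $1\le\lambda_i\le\lceil1/\eta\rceil$ at random, and put
$\phi=\sum\lambda_i\phi_i$. At a good point where some $\phi_i$ is nonzero,
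$\phi$ vanishes with probability at most $\eta$. Hence one choice of the
$\lambda_i$ gives
\[
 z(\phi)=1-\gamma_j+O(\eta)
\]
for both sequences at once.

The two resulting functions satisfy the hypotheses of Lemma~\ref{lem:density}.
By Lemma~\ref{lem:types}, we can take $\delta$ independent of $\eta$. So the
two values of $\gamma_j$ differ by $O_\delta(\eta)$, and they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Every $\beta\in\Sigma\setminus\{2\}$ is the limit of a sequence of some type.
Lemmas~\ref{lem:types} and~\ref{lem:size} show that $\Sigma$ is countable. It
is closed by a diagonal argument, so it is a nowhere dense compact set of
measure zero.

Given any open neighbourhood of $\Sigma$, all ratios $|B|/p$ in $[3/2,2]$ lie
in it once $p$ is large. We can take this neighbourhood to be a finite union of
intervals of arbitrarily small total length. Together with Blokhuis' lower
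bound, this proves (1). For (2), choose a subinterval whose closure misses
$\Sigma$.
\end{proof}

\end{document}
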